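\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\smallskip\noindent\emph{Proof.}}{Q.E.D.\bigbreak}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\F{{\mathbb F}}\def\P{{\mathbb P}}\def\O{{\cal O}}
\def\cX{{\cal X}}\def\cY{{\cal Y}}\def\cE{{\cal E}}\def\cG{{\cal G}}
\def\fh{{\mathfrak h}}\def\fm{{\mathfrak m}}\def\ft{{\mathfrak t}}
\def\Spec{{\mathrm{Spec}}}\def\CH{{\mathrm{CH}}}\def\NS{{\mathrm{NS}}}
\def\Pic{{\mathrm{Pic}}}\def\End{{\mathrm{End}}}\def\Coker{{\mathrm{Coker}}}
\def\SO{{\mathrm{SO}}}\def\SL{{\mathrm{SL}}}\def\Lie{{\mathrm{Lie}}}
\def\tr{{\mathrm{tr}}}\def\dv{{\mathrm{div}}}\def\reg{{\mathrm{reg}}}
\def\ql{{\Q_\ell}}\def\zl{{\Z_\ell}}\def\qlb{{\overline{\Q}_\ell}}
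\def\qzl{{\Q_\ell/\Z_\ell}}\def\Qb{{\overline{\Q}}}\def\lra{\longrightarrow}

\begin{document}

\title{Infinite torsion in the Chow group of 0-cycles on surfaces
not defined over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
Asakura and Saito found $p$-adic surfaces with infinite torsion in $\CH_0$
among hypersurfaces with algebraically independent coefficients. We show that
a single transcendental parameter, in arbitrary position, produces the same
phenomenon. If a complex curve $C$ is not defined over $\Qb$, and its Jacobian
does not vary only along Shimura curves, then $\CH_0(C\times C)$ has infinite
torsion over $p$-adic fields for almost all reductions. For every surface with
$p_g\geq2$, large monodromy and odd transcendental rank, the local variant of
the Bloch--Kato conjecture fails for almost all reductions. The main tool is a
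purity theorem for the boundary map on $\CH^2(X,1)$. It reduces these results
to problems of unlikely intersections, which are solved by the Andr\'e--Oort
theorem and by point counting.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective surface over a field $K$. The torsion subgroup
of $\CH_0(X)$ is expected to be finite when $K$ is a number field. Over a
$p$-adic field it is finite if $H^2(X,\O_X)=0$ \cite{CTR}. After Rosenschon
and Srinivas \cite{RS} had found infinite torsion among $1$-cycles on a
$p$-adic fourfold, Asakura and Saito \cite{AS} found it among $0$-cycles on a
$p$-adic surface. Asakura \cite{A} later gave an example with infinite
$p$-primary torsion.

The surfaces of \cite{AS} lie in $\P^3$ and have algebraically independent
coefficients, so that Nori's connectivity theorem can be applied on the whole
parameter space. At the other extreme, for surfaces defined over a number
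field, Beilinson's conjectures predict finiteness of $\CH_0(X)\{\ell\}$ at
places of good reduction prime to $\ell$. One would like to know where the
dividing line is. The purpose of this paper is to show, for large classes of
surfaces, that finiteness breaks down as soon as one leaves $\Qb$.

\medbreak
We first explain how a complex surface $X$, always smooth, projective and
connected, gives rise to $p$-adic ones. A {\it model} of $X$ is a smooth
projective morphism
$$
f:\cX\lra S=\Spec(R),
$$
where $R\subset\C$ is a subring, finitely generated and smooth over $\Z$, and
$\cX\otimes_R\C\cong X$. We {\it refine} a model by enlarging $R$. Let $k_0$
be the algebraic closure of $\Q$ in the fraction field of $R$. Then
$S_\C=S\otimes_{\O_{k_0}}\C$ is a connected smooth variety. We denote its
dimension by $\delta$.

A {\it realization} at a closed point $s\in S$ is an injective homomorphism
$R\to\O_K$, with $K$ a $p$-adic field, such that the closed point of
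$\Spec(\O_K)$ maps to $s$. It gives a surface $X_K=\cX\otimes_RK$ with good
reduction. Realizations exist for every $s$ and every $K$ whose residue field
contains $k(s)$, by the smoothness of $S$ and Baire's theorem. A set $\cE$ of
closed points of $S$ is {\it negligible} if, for each prime $p$, the number of
points of $S(\F_{p^n})$ lying over $\cE$ is $o(p^{n\delta})$ as $n\to\infty$.
The complement of a negligible set contains infinitely many points of every
sufficiently large characteristic.

The {\it monodromy group} of a piece of the cohomology of $X$ is the identity
component of the Zariski closure, over $\Q$, of the image of $\pi_1(S_\C)$.
It is semisimple and does not depend on the model. The same definitions apply
to a curve $C$. We call $C$ {\it exceptional} if, for every $\Q$-simple factor
$H_1$ of the monodromy group of $H_1(C,\Q)$, the Lie group $H_1(\R)$ is
locally isomorphic to the product of $\SL_2(\R)$ and a compact group. The
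monodromy group is trivial exactly when $C$ is defined over $\Qb$, and such
curves are exceptional. The other exceptional curves are those whose Jacobians
vary only along Shimura curves.

Our first main result is:

\begin{thm}\label{main}
Let $C$ be a smooth projective complex curve which is not exceptional, and put
$X=C\times C$. There are a model of $X$ and a negligible set $\cE$ such that,
for every realization $R\to\O_K$ at a point $s\notin\cE$,
$$
\CH_0(X_K)\supset\qzl\qquad\text{for every prime }\ell\neq p .
$$
\end{thm}

\begin{cor}\label{maincor}
Let $C$ be a complex curve whose Jacobian has endomorphism ring $\Z$ and whose
genus is not a power of $4$. Then either $C$ is defined over a number field,
or the conclusion of Theorem \ref{main} holds.
\end{cor}

For example, Theorem \ref{main} applies to $y^2=h(x)(x-t)$, where
$h\in\Q[x]$ is any squarefree polynomial of even degree $\geq4$ and $t$ is any
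transcendental number (see \cite{KS}, 10.1.16, for the monodromy). The two
alternatives in Corollary \ref{maincor} are mutually exclusive if Beilinson's
conjectures hold (see {\bf 2.1}). Some exception for Shimura curves is
necessary: by Spie\ss\ \cite{Sp}, the prime-to-$p$ torsion is finite for every
product of two elliptic curves with good reduction.

\medbreak
For general surfaces the natural object is the regulator map
$$
\reg:\CH^2(X_K,1)\otimes\ql\lra H^1(K,H^2(X_{\overline K},\ql(2))).
$$
For $\ell\neq p$, the local variant of the Bloch--Kato conjecture studied in
\cite{AS} asserts its surjectivity. Let $\rho$ be the Picard number of the
complex surface $X$, and let $T\subset H^2(X,\Q)$ be the orthogonal complement
of $\NS(X)$. For a realization we write $Y$ for the special fiber and $r$ for
the rank of $\Pic(Y)$.

\begin{thm}\label{main2}
Let $X$ be a complex surface with $p_g\geq2$ such that the monodromy group of
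$T$ is $\SO(T)$.
\begin{itemize}
\item[(1)] Suppose that $\dim T$ is odd. There are a model and a negligible
set $\cE$ such that, for every realization at a point $s\notin\cE$ and every
$\ell\neq p$, the cokernel of $\reg$ has dimension one and
\begin{equation}\label{formula}
\CH_0(X_K)\{\ell\}\cong(\qzl)^{\oplus(r-\rho)}\oplus\text{(finite group)}.
\end{equation}
This group is infinite if and only if the Tate conjecture holds for $Y$.
\item[(2)] Suppose that the image of the period map has dimension at least
two. There is a model such that \eqref{formula} holds for every realization
and every $\ell\neq p$.
\end{itemize}
\end{thm}

For example, let $X\subset\P^3_\C$ be a smooth surface of degree $d\geq5$ whose
primitive cohomology has the full special orthogonal group as its Hodge group.
If $X$ is not defined over $\Qb$, the period map is not constant, by the
infinitesimal Torelli theorem. The monodromy group is then a nontrivial normal
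subgroup of $\SO(T)$ \cite{An}, hence all of it. Thus (1) applies to every
such $X$ of even degree. Part (2) applies in any degree once the image of
$S_\C$ in the moduli space has dimension two or more.

We do not settle the case of surfaces defined over a number field, which is
asked about in \cite{AS}, Remark 3.2(3). Our results show that a hypothesis of
this kind cannot be avoided. They may be compared with the theorem of Green,
Griffiths and Paranjape \cite{GGP}, according to which the Bloch--Beilinson
conjecture on the Albanese kernel does not extend to fields of transcendence
degree one.

\medbreak
The proofs have two steps. The first is Theorem \ref{purity} in \S3: a divisor
class on $Y$ can be the boundary of an element of $\CH^2(X_K,1)$ only if it is
a combination of classes which extend along divisors of $S$ through $s$. A
link between higher Chow cycles and Noether--Lefschetz loci is familiar in
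Hodge theory (\cite{MS}, \cite{CL}). The point here is that it holds at a
closed point in mixed characteristic, although the cycles may be defined only
over singular ramified covers of $S$. No connectivity theorem is used.

The second step shows that, for almost all $s$, some class does not extend in
this way. In \S4 we do this for the graph of Frobenius on $C\times C$. We use
Serre's Frobenius tori \cite{Se}, generic elements in the spirit of Prasad and
Rapinchuk \cite{PR}, and the Andr\'e--Oort theorem \cite{Ts}. In \S5 we treat
general surfaces. Part (2) of Theorem \ref{main2} rests on the geometric
Zilber--Pink theorem of Baldi, Klingler and Ullmo \cite{BKU}, which does not
cover one-parameter families. For part (1) we follow the Pila--Zannier
strategy, and compare a count of Noether--Lefschetz divisors with the
Artin--Tate formula. The passage from the boundary map to torsion is due to
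\cite{AS} and \cite{SS}. It is recalled in \S2.

\medbreak\noindent{\it Notations}.
For an abelian group $M$, we write $M\{\ell\}$ for its $\ell$-primary torsion
subgroup and $M_\Q$ for $M\otimes\Q$. A bar over a point of a scheme denotes a
geometric point above it. We write $a\ll b$ if $a\leq cb$ for a constant $c$,
whose dependence is indicated in the text.

\section{Review on the boundary map and monodromy}

{\bf 2.1:}
Let $X_K$ be a surface over a $p$-adic field with a smooth projective model
over $\O_K$, and let $Y$ be the special fiber, over the residue field $k$. The
localization sequence gives
$$
\partial:\CH^2(X_K,1)\lra\Pic(Y).
$$
The group $\Pic(Y)$ is finitely generated and $\Pic(Y)_\Q=\NS(Y)_\Q$. The
image of $\partial$ contains the reduction of every line bundle on the model.

\begin{lem}[\cite{AS}]\label{torsion}
Let $c$ be the rank of $\Coker(\partial)$. For every $\ell\neq p$,
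$$
\CH_0(X_K)\{\ell\}\cong(\qzl)^{\oplus c}\oplus\text{(finite group)}.
$$
\end{lem}

\begin{pf}
By \cite{AS}, Theorem 4.1, which is deduced from \cite{SS}, the boundary map
$\CH^2(X_K,1,\qzl)\to\Pic(Y)\otimes\qzl$ is surjective with finite kernel. The
quotient of its source by $\CH^2(X_K,1)\otimes\qzl$ is $\CH_0(X_K)\{\ell\}$.
This group therefore maps onto $\Coker(\partial)\otimes\qzl$ with finite
kernel.
\end{pf}

For a surface over a number field, Beilinson's conjectures predict that the
sum of the boundary maps at the good places has torsion cokernel (cf.\
\cite{LS}). This would give $c=0$.

\medbreak\noindent{\bf 2.2:}
For $\ell\neq p$ the representation $H^2(X_{\overline K},\ql(2))$ is
unramified of weight $-2$. Restriction to inertia thus gives
$$
H^1(K,H^2(X_{\overline K},\ql(2)))\cong
H^2(Y_{\overline k},\ql(1))^{{\mathrm{Gal}}(\overline k/k)}.
$$
Up to sign, $\reg$ becomes the composite of $\partial$ with the cycle class
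map of $Y$ (\cite{LS}, \S5). Writing $\tau(Y)$ for the dimension of the right
hand side, we get
\begin{equation}\label{coker}
\dim\Coker(\reg)=\tau(Y)-{\mathrm{rank}}({\mathrm{Image}}\,\partial).
\end{equation}

\medbreak\noindent{\bf 2.3:}
Call a model {\it good} if $S$ is the complement of a relative normal crossing
divisor in a smooth projective scheme over some $\O_{k_0}[1/N]$. Every model
becomes good after inverting an integer. Let $S_0$ be a connected component of
$S\otimes\F_p$ for a good model. Consider finitely many $\ell$-adic cohomology
sheaves of the family, with $\ell\neq p$. They are tamely ramified along the
boundary. Hence specialization identifies the image $\Pi^g$ of the geometric
fundamental group of $S_0$ with the closure of the image of $\pi_1(S_\C)$
(\cite{SGA1}, XIII, \S2). Let $\Pi\supset\Pi^g$ be the image of $\pi_1(S_0)$.
We give each coset of $\Pi^g$ the translate of the Haar probability measure.

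\begin{lem}\label{cheb}
Let $\Xi\subset\Pi$ be closed and stable under conjugation. Suppose that it
has measure at most $\epsilon$ in every coset of $\Pi^g$. Then the number of
points of $S_0(\F_{p^n})$ whose Frobenius lies in $\Xi$ is at most
$([k_0:\Q]\epsilon+o(1))p^{n\delta}$.
\end{lem}

\begin{pf}
For an open normal subgroup $U\subset\Pi$, the measure of $\Xi U\cap g\Pi^g$
is a locally constant function of $g$. As $U$ shrinks, it decreases to the
measure of $\Xi\cap g\Pi^g$. Given $\epsilon'>\epsilon$, compactness provides
a $U$ for which it is everywhere less than $\epsilon'$. Now apply the
Chebotarev theorem over finite fields (\cite{KS}, 9.7.13) to $\Pi/U$.
\end{pf}

\section{Purity for the boundary map}

Let $f:\cX\to S$ be any model and $s\in S$ a closed point of characteristic
$p$. Let $A_0$ be the strict henselization of $S$ at $\bar s$. For
$z\in\Spec(A_0)$ and $\ell\neq p$, smooth and proper base change identify
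$H^2(\cX_{\bar z},\ql(1))$ with $H^2(\cX_{\bar s},\ql(1))$. Under this
identification $\NS(\cX_{\bar z})_\Q\subset\NS(\cX_{\bar s})_\Q$ (\cite{MP},
\S3). Put
$$
\Sigma_s=\sum_{z\in\Spec(A_0),\ {\mathrm{ht}}(z)=1}\NS(\cX_{\bar z})_\Q
\ \subset\ \NS(\cX_{\bar s})_\Q .
$$
One of these points $z$ has characteristic $p$, and it lies over a generic
point of $S\otimes\F_p$. The others have characteristic zero.

\begin{thm}\label{purity}
For every realization at $s$, the image of
$\partial:\CH^2(X_K,1)\to\NS(Y)_\Q$ is contained in $\Sigma_s$.
\end{thm}

We need a lemma on valuations. It goes back to Mumford's use of negative
definiteness for normal surface singularities.

\begin{lem}\label{val}
Let $A$ be a strict henselization of a normal integral scheme $S'$, flat and
of finite type over $\Z$, and let $L$ be the fraction field of $A$. Let
$v:L^\times\to\Z$ be a valuation which is nonnegative on $A$. There is an
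integer $N\geq1$ such that, for all $n\geq1$ and $u\in L^\times$,
$$
\dv_A(u)\equiv0\pmod n\quad\Longrightarrow\quad Nv(u)\equiv0\pmod n .
$$
\end{lem}

\begin{pf}
Take a projective alteration of $S'$ with regular source (\cite{dJ}, 8.2), and
let $Z$ be a connected component of its base change to $A$. Then $Z$ is
regular, and it is projective and birational over $\Spec(A')$ for a normal
local ring $A'$ finite over $A$. Height one primes of $A'$ lie over height one
primes of $A$. Let $E_1,\dots,E_m$ be the exceptional prime divisors of
$Z\to\Spec(A')$. The hypothesis on $u$ gives
$$
\dv_Z(u)=nB+\sum a_iE_i
$$
for a divisor $B$. Hence $\sum a_i(E_i\cdot\Gamma)\equiv0\pmod n$ for every
curve $\Gamma$ in the closed fiber.

By the negativity lemma (see \cite{BMP}, \S2, for excellent schemes), an
exceptional divisor which has degree zero on all these curves is zero. We can
therefore choose $\Gamma_1,\dots,\Gamma_m$ with
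$N_1=|\det(E_i\cdot\Gamma_j)|\neq0$. Then $N_1a_i\equiv0\pmod n$ for all $i$,
so $\dv_Z(u^{N_1})$ is divisible by $n$.

Extend $v$ to the function field of $Z$, with values in $e^{-1}\Z$. The
extension has a center on $Z$, where the local ring is factorial. There
$u^{N_1}$ is a unit times an $n$-th power. Thus $N=eN_1$ has the required
property.
\end{pf}

\noindent{\it Proof of Theorem \ref{purity}.}
Fix $\ell\neq p$, and let
$$
\alpha\in H^2(\cX_{\bar s},\zl(1))=\varprojlim_nH^2(\cX_{A_0},\mu_{\ell^n})
$$
be orthogonal to $\Sigma_s$. By Poincar\'e duality it suffices to prove
$(\partial\xi\cdot\alpha)=0$ for $\xi\in\CH^2(X_K,1)$.

For a field $L$ over $A_0$ and $\xi\in\CH^2(\cX_L,1)$, let
$c_n(\xi)\in H^3(\cX_L,\mu_{\ell^n}^{\otimes2})$ be the cycle class, and put
$$
u_n(\xi)=f_*(c_n(\xi)\cup\alpha)\in H^1(L,\mu_{\ell^n})=L^\times/\ell^n .
$$
Cycle classes, cup products and $f_*$ are compatible with localization. So
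for a discrete valuation $w$ of $L$ whose ring is an $A_0$-algebra, with
boundary map $\partial_w$, we have
\begin{equation}\label{res}
w(u_n(\xi))\equiv\pm(\partial_w\xi\cdot\alpha)\pmod{\ell^n}.
\end{equation}
Let $E$ be the fraction field of $R$. Extend $R\to\O_K$ to a local
homomorphism from $A_0$ to the ring of integers of $K^{\mathrm{ur}}$. It is
injective, because $A_0$ is a domain algebraic over $R$. Let $v$ be the
valuation of $K^{\mathrm{ur}}$.

\begin{claim}\label{finite}
If $\xi$ is defined over a subfield $E'\subset K$ finite over $E$, then
$(\partial\xi\cdot\alpha)=0$.
\end{claim}

Let $L\subset K^{\mathrm{ur}}$ be the field generated by $E'$ and $A_0$, and
let $A$ be the integral closure of $A_0$ in $L$. Then $A$ is a strict
henselization of the normalization of $S$ in $E'$. A height one prime $w$ of
$A$ lies over a height one prime $z$ of $A_0$. The class of $\partial_w\xi$
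thus belongs to $\NS(\cX_{\bar z})_\Q\subset\Sigma_s$. By \eqref{res}, the
divisor on $\Spec(A)$ of a representative of $u_n(\xi)$ is divisible by
$\ell^n$. Lemma \ref{val} and \eqref{res} for $v$ give
$N(\partial\xi\cdot\alpha)\equiv0\pmod{\ell^n}$, with $N$ independent of $n$.
This proves the claim.

\medbreak
Now let $\xi$ be arbitrary. There are a smooth $E$-variety $U$, an element
$\widetilde\xi\in\CH^2(\cX_E\times U,1)$ and a point $a\in U(K)$ such that
$\xi=\widetilde\xi(a)$. Fix $n$. By proper base change over the henselization
of $U_K$ at $a$, the class $c_n(\widetilde\xi)$ agrees with the pull-back of
$c_n(\xi)$ over an \'etale neighborhood of $a$ having a $K$-point above $a$.
Hence $c_n(\widetilde\xi(a'))=c_n(\xi)$ for all $a'\in U(K)$ which are
$p$-adically close to $a$.

Using \'etale coordinates on $U$ and the density of $\Qb\cap K$ in $K$, we can
choose such an $a'$ algebraic over $E$. Claim \ref{finite} and \eqref{res} now
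give $(\partial\xi\cdot\alpha)\equiv0\pmod{\ell^n}$. As $n$ is arbitrary, the
proof is complete. Q.E.D.

\begin{rem}
\rm For the universal family of smooth surfaces of degree $d\geq5$ in $\P^3$,
the Noether--Lefschetz locus contains no divisor \cite{Gr}, and the generic
Picard number is one in every characteristic \cite{D2}. So $\Sigma_s$ is
spanned by the hyperplane class, and Theorem \ref{purity} gives a new proof of
the main theorem of \cite{AS}.
\end{rem}

\section{Proof of Theorem \ref{main}}

By Lemma \ref{torsion} and Theorem \ref{purity}, it is enough to find a model
for which
\begin{equation}\label{bad}
\cE=\{s\ :\ \NS(\cX_s)_\Q\subset\Sigma_s\}
\end{equation}
is negligible.

\medbreak\noindent{\bf 4.1:}
Take a model of $C$, with Jacobian $J\to S$ of dimension $g$, and let $\cX$ be
its fiber square. Put $V=H_1(C,\Q)$. Let $G$ be the Mumford--Tate group of $V$,
let $\Gamma$ be the image of $\pi_1(S_\C)$, and let $H$ be the monodromy group.

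We use the following consequence of Deligne's theorem on absolute Hodge
classes (\cite{D1}, 2.9, 2.11 and 6.2). For an abelian variety over a finitely
generated subfield of $\C$, an open subgroup of the Galois group acts on all
the rational Tate modules through the Mumford--Tate group. After refining the
model we may thus assume:
\begin{itemize}
\item[(a)] $6$ is invertible on $S$ and $J[3]$ is constant;
\item[(b)] for every $\ell$, the group $\pi_1(S[1/\ell])$ acts on
$V\otimes\ql$ through $G(\ql)$.
\end{itemize}
By (a), $\Gamma$ is neat, so its Zariski closure is $H$. By (b), $G$ is the
generic Mumford--Tate group on $S_\C$, and $H$ is normal in $G$ \cite{An}.

Since $C$ is not exceptional, $H$ has a $\Q$-simple factor $H_1$ whose
symmetric space $D_1$ has complex dimension at least two. Let $G_1$ be the
adjoint group of $H_1$. It is a factor of the adjoint group of $G$. The
corresponding component of the period map is an algebraic morphism
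$$
\Phi_1:S_\C\lra\Gamma_1\backslash D_1
$$
to a connected Shimura variety of abelian type. A point $\Phi_1(y)$ is special
if and only if the Mumford--Tate group of $J_y$ projects to a torus in $G_1$.

\begin{claim}\label{AO}
Only finitely many prime divisors of $S_\C$ are mapped by $\Phi_1$ to a
special point.
\end{claim}

The map $\Phi_1$ is not constant, since its monodromy is infinite. If its
image has dimension at least two, it contracts only finitely many divisors to
points. Otherwise the closure of the image is a curve. This curve lies in no
proper special subvariety, and it is not special because $\dim D_1\geq2$. By
the Andr\'e--Oort theorem, which holds in abelian type by \cite{Ts}, it
contains only finitely many special points. The claim follows.

\medbreak
Shrinking $S$, we may now also assume:
\begin{itemize}
\item[(c)] no prime divisor of $S_\C$ is mapped to a special point, and the
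model is good.
\end{itemize}

\medbreak\noindent{\bf 4.2:}
We formulate two conditions on the Frobenius element $\varphi\in G(\ql)$ of a
point of $S(\F_q)$, with $\ell\nmid q$. It is semisimple. Let $T_\varphi$ be
the Zariski closure of the group it generates. The argument for the next lemma
is Serre's \cite{Se}.

\begin{lem}\label{serre}
There is a conjugation invariant regular function $P$ on $G_{\qlb}$, not
identically zero on any coset of $H$, with the following property. If
$\varphi$ is a Frobenius element and $P(\varphi)\neq0$, then $T_\varphi$
contains a maximal torus of $H_{\qlb}$. Moreover $T_{\varphi^N}=T_\varphi$ for
all Frobenius elements and all $N\geq1$.
\end{lem}

\begin{pf}
Let $a_1,\dots,a_{2g}\in\Qb$ be the eigenvalues of $\varphi$, and put
$a^m=\prod a_i^{m_i}$ for $m\in\Z^{2g}$. By (a) we have $a_i\equiv1\pmod3$.
So $a^m$ is a root of unity only if $a^m=1$. This gives the last assertion.

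The $a_i$ are units away from $p$, and all their archimedean absolute values
are $q^{1/2}$. If $a^m$ is a unit at all places $w|p$, then $\sum m_i=0$ by the
product formula, and $a^m=1$ by Kronecker's theorem. The lattice
$\{m:a^m=1\}$ is therefore the orthogonal complement of the vectors
$(w(a_i)/w(q))_i$. Their entries are slopes of Newton polygons, so they lie in
$[0,1]$ and have denominators at most $2g$. Hence there is a finite set
$M\subset\Z^{2g}$, stable under permutations and independent of $\varphi$,
which contains generators of this lattice.

Let $T_G$ be a maximal torus of $G_\qlb$ with weights
$\chi_1,\dots,\chi_{2g}$ on $V$, and let $T_H\subset T_G$ be the corresponding
maximal torus of $H$. The product of the functions $\chi^m-1$, over those
$m\in M$ with $\chi^m|_{T_H}\neq1$, is invariant under the Weyl group. It
extends to a class function $P$ on $G$. Every coset of $H$ contains an element
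$b$ centralizing $H$, and $P$ does not vanish identically on $bT_H$.

Finally, suppose that $P(\varphi)\neq0$, and conjugate $\varphi$ into $T_G$.
The group $T_\varphi$ is cut out by the characters $\chi^m$ with $m\in M$ and
$\chi^m(\varphi)=1$. All of them are trivial on $T_H$.
\end{pf}

For all large $\ell$, the lattice $H_1(C,\zl)$ defines a semisimple model of
$H$ over $\zl$. We consider only the infinitely many such $\ell$ for which $H$
is split over $\zl$. For each of them fix a simple factor $\cG$ of $G_1$ over
$\zl$. Let $\fh'\subset\Lie(H)\otimes\ql$ be the corresponding ideal and $W$
the Weyl group of $\cG$. By (b), the action of $\pi_1(S[1/\ell])$ on $\fh'$ is
given by a homomorphism to $\cG(\zl)$.

Let ${\cal T}$ be a maximal torus of $\cG_{\F_\ell}$ on whose roots the
Frobenius of $\F_\ell$ acts by a Coxeter element. We say that an element of
$\cG(\zl)$ is {\it of Coxeter type} if its reduction is conjugate in
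$\cG(\F_\ell)$ to an element of ${\cal T}(\F_\ell)$ on which no root takes the
value $1$. Its connected centralizer is then a maximal torus of $\cG$ over
$\zl$ lifting a conjugate of ${\cal T}$. In particular
${\mathrm{Gal}}(\qlb/\ql)$ acts on the roots of this torus through the group
generated by a Coxeter element.

\begin{claim}\label{density}
Fix $p$ and $\epsilon>0$. There are finitely many primes $\ell\neq p$ as above
with the following property. For $q=p^n$ large, all but $\epsilon q^\delta$
points of $S(\F_q)$ have, at one of these primes, a Frobenius $\varphi$ which
is of Coxeter type and satisfies $P(\varphi)\neq0$.
\end{claim}

Let $\cG^+\subset\cG(\F_\ell)$ be the image of the $\F_\ell$-points of the
simply connected cover. The quotient $\cG(\F_\ell)/\cG^+$ is abelian of
bounded order, and ${\cal T}(\F_\ell)$ maps onto it by Lang's theorem. The
torus ${\cal T}$ has at least $|\cG(\F_\ell)|/(|W|\,|{\cal T}(\F_\ell)|)$
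conjugates. The proportion of non-regular elements in ${\cal T}(\F_\ell)$ is
$O(1/\ell)$, and a regular element lies in a unique maximal torus. So for
large $\ell$, the Coxeter condition holds for a proportion at least $1/(2|W|)$
of each coset of $\cG^+$.

Let $\widetilde H$ be the simply connected cover of $H$. By strong
approximation for Zariski dense subgroups (\cite{N}, Theorem 5.4), the closure
of $\Gamma$ in $\prod_{\ell>\ell_0}H(\zl)$ contains the image of
$\prod_{\ell>\ell_0}\widetilde H(\zl)$ for some $\ell_0$. Choose $m$ large
primes $\ell\neq p$ as above, and define $\Pi^g\subset\Pi$ as in {\bf 2.3}.
In each coset of $\Pi^g$, the elements which are of Coxeter type at none of
these primes have measure at most $(1-1/(2|W|))^m$. The zero set of each of
the functions $P$ has measure zero, because $\Pi^g$ is open in the product of
the groups $H(\ql)$. The claim follows from Lemma \ref{cheb} on taking $m$
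large.

\medbreak\noindent{\bf 4.3:}
In view of Claim \ref{density}, the next claim shows that the set \eqref{bad}
is negligible.

\begin{claim}\label{key}
Let $s$ be the image of a point of $S(\F_q)$ whose Frobenius $\varphi$, at some
prime $\ell$, is of Coxeter type and satisfies $P(\varphi)\neq0$. Then the
graph of some power of the Frobenius endomorphism of the curve over $k(s)$ does
not belong to $\Sigma_s$.
\end{claim}

\begin{pf}
Identify $V_\ell=V\otimes\ql$ with the rational Tate module of $J_{\bar s}$,
and hence with that of $J_{\bar z}$ for all $z\in\Spec(A_0)$. The middle
K\"unneth component of a class in $\NS(\cX_{\bar z})_\Q$ is an element of
$\End(J_{\bar z})_\Q\subset\End(V_\ell)$. The graphs in the statement give in
this way all the powers $\varphi^j$, $j\geq0$. It therefore suffices to find
$\eta\in\End(V_\ell)\otimes\qlb$ such that
\begin{itemize}
\item[(i)] $\tr(\eta\varphi^j)\neq0$ for some $j\geq0$;
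\item[(ii)] $\tr(\eta b)=0$ for all $b\in\End(J_{\bar z})$ and all
$z\in\Spec(A_0)$ of height one.
\end{itemize}

Let $\ft\subset\fh'$ be the centralizer of $\varphi$. It is a Cartan
subalgebra, and Lemma \ref{serre} gives $\ft\subset\Lie(T_\varphi)$. The
Galois group of $\ql$ permutes the roots of $\ft$ through the powers of a
Coxeter element $w$, say of order $h$. Let $w$ act $\qlb$-linearly on
$\ft\otimes\qlb$, and let $\zeta$ be a primitive $h$-th root of unity. The
eigenspaces of $w$ for $\zeta$ and $\zeta^{-1}$ are lines, on which no root
vanishes (\cite{Ko}, \S9). Let $\eta$ span the $\zeta$-eigenspace. For every
root $\beta$, with coroot $\beta^\vee$, we then have
\begin{equation}\label{cox}
\sum_{i=0}^{h-1}\zeta^{-i}w^i(\beta^\vee)\in\qlb^{\,\times}\cdot\eta .
\end{equation}

The element $\eta$ is nonzero and lies in
$\Lie(T_\varphi)\subset\qlb[\varphi]$. As $\varphi$ is semisimple, the trace
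form of $V_\ell$ is nondegenerate on $\qlb[\varphi]$. This proves (i).

For (ii) it is enough to find a Lie algebra $\fm\subset\End(V_\ell)$ which
commutes with $\End(J_{\bar z})$ and satisfies
$\eta\in[\fm,\fm]\otimes\qlb$. Indeed $\tr([x,x']b)=0$ whenever $b$ commutes
with $x$ and $x'$. If $z$ has characteristic $p$, the endomorphisms of
$J_{\bar z}$ commute with an open subgroup of $\Pi^g$. We may then take
$\fm=\Lie(H)\otimes\ql$, by {\bf 2.3}.

Suppose that $z$ has characteristic zero. Its image $z_0\in S$ is the generic
point of a prime divisor of $S\otimes\Q$. There are only countably many
special points. So by (c) there is a point $y\in S_\C(\C)$ above $z_0$ such
that $\Phi_1(y)$ is not special. We take $\bar z$ above $y$. Let $M_y$ be the
Mumford--Tate group of $J_y$, and put
$$
\fm=\Lie(M_y)\otimes\ql\subset\Lie(G)\otimes\ql .
$$
This is a reductive Lie algebra commuting with $\End(J_{\bar z})$. The
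projection of $\Lie(M_y)$ to $\Lie(G_1)$ is not abelian and is defined over
$\Q$. Since ${\mathrm{Gal}}(\Qb/\Q)$ permutes the simple factors of $G_1$
transitively, the projection of $\fm$ to $\fh'$ is not abelian either.

The image of the Galois group of $k(z_0)$ contains a positive power of
$\varphi$. To see this, take the closure of the image of $z$ in the
henselization of $S$ at $s$. Its normalization is henselian local with finite
residue field, and the Galois group of its function field maps onto that of
its residue field. By Deligne's theorem, some power $\varphi^N$ with $N\geq1$
lies in $M_y(\ql)$. Lemma \ref{serre} now gives $\ft\subset\fm$.

The nonzero weight spaces of $\ft$ in $\Lie(G)\otimes\qlb$ are the root spaces
of $\fh'$. Let $\Psi$ be the set of roots occurring in $\fm\otimes\qlb$. It is
not empty, since otherwise $\fm$ would project into $\ft$. We have
$\Psi=-\Psi$ because $\fm$ is reductive. So
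$\beta^\vee\in[\fm,\fm]\otimes\qlb$ for all $\beta\in\Psi$. Finally $\Psi$ is
stable under $w$, because $\fm$ and $\ft$ are defined over $\ql$. By
\eqref{cox} we obtain $\eta\in[\fm,\fm]\otimes\qlb$.
\end{pf}

This completes the proof of Theorem \ref{main}.

\medbreak\noindent{\it Proof of Corollary \ref{maincor}.}
Suppose that $C$ is not defined over $\Qb$. Then $H\neq1$: finite monodromy
would make the period map constant, and by Torelli's theorem $C$ would be
isomorphic to a fiber over a $\Qb$-point.

As the endomorphism ring is $\Z$, the representation $V_\C$ of $G$ is
irreducible. It is a tensor product $V_1\otimes\cdots\otimes V_m$ indexed by
the simple factors of $G_\C$. The Hodge cocharacter has only two weights, so
it is noncentral in exactly one factor. By the minimality of $G$, the adjoint
group of $G$ is $\Q$-simple. Hence $H$ is the derived group of $G$, and the
$V_i$ are Galois conjugate.

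If $C$ were exceptional, all factors would be of type $A_1$ and all $V_i$ would
have dimension two. Since $V$ is symplectic, $m$ would be odd, and
$g=2^{m-1}$ would be a power of $4$. Q.E.D.

\section{Proof of Theorem \ref{main2}}

The hypotheses imply $\dim T>2p_g\geq4$, since otherwise the form on $T$ would
be definite and the monodromy finite. Thus $\SO(T)$ is absolutely simple.
Choose a good model with the following properties:
\begin{itemize}
\item $6$ is invertible on $S$, and the sheaves $R^if_*\O_\cX$ are locally
free;
\item $\NS(X)$ is generated by line bundles on $\cX$;
\item $\pi_1(S)$ acts trivially modulo $3$ on $H^2(X,\Z_3(1))$ modulo torsion.
\end{itemize}
The orthogonal complement of $\NS(X)$ defines a polarized integral variation
of Hodge structure on $S_\C$ with fiber $T$. We twist it to have weight zero,
so that its types are $(1,-1)$, $(0,0)$ and $(-1,1)$. By the last condition,
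$\pi_1(S)$ acts on $T\otimes\Q_3$ through $\SO(T)$, and no element has a root
of unity other than $1$ as an eigenvalue.

\medbreak\noindent{\bf 5.1:}
An {\it NL divisor} is a prime divisor $Z$ of $S\otimes\Q$, with generic point
$z$, such that $\cX_{\bar z}$ has Picard number greater than $\rho$.

\begin{claim}\label{noNL}
If $s$ lies in the closure of no NL divisor, then $\Sigma_s=\NS(X)_\Q$. For
every realization at $s$ the image of $\partial$ has rank $\rho$, and
\eqref{formula} holds.
\end{claim}

The points of characteristic zero contribute only $\NS(X)_\Q$ to $\Sigma_s$,
by assumption. A divisor class at the point of characteristic $p$ is fixed by
an open subgroup of $\Pi^g$. By {\bf 2.3} its component in $T\otimes\Q_3$ is
zero. This proves the first assertion. The rest follows from Theorem
\ref{purity} and {\bf 2.1}.

\medbreak
We can now prove Theorem \ref{main2} (2). Let $\Phi$ be the period map, and
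$D$ the period domain. We use the following case of the geometric
Zilber--Pink theorem (\cite{BKU}, Theorem 3.1). Call a special subvariety
$Z\subset S_\C$, with generic Mumford--Tate domain $D_Z\subset D$, atypical if
$$
\dim\Phi(S_\C)-\dim\Phi(Z)<\dim D-\dim D_Z .
$$
If the adjoint generic Mumford--Tate group is simple, the atypical special
subvarieties with $\dim\Phi(Z)>0$ are not Zariski dense.

Shrink $S$ so that $\Phi$ has constant rank, which is at least two. A complex
component $Z$ of an NL divisor is special. It satisfies $\dim\Phi(Z)>0$, and
the left hand side above is at most one. The right hand side is at least
$p_g\geq2$, because a fixed nonzero class in $T$ is of Hodge type on $D_Z$.
Hence there are only finitely many NL divisors. We remove their closures from
$S$ and apply Claim \ref{noNL}.

\medbreak\noindent{\bf 5.2:}
For part (1) we count NL divisors. Embed $S$ as a closed subscheme of an
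affine space over $\O_{k_0}$. For an NL divisor $Z$, let $\deg Z$ be the degree
of $Z\otimes_{k_0}\C$. Let $\Delta(Z)$ be the minimum of $|\lambda^2|$ over the
non-torsion classes $\lambda\in\NS(\cX_{\bar z})$ orthogonal to $\NS(X)$.

\begin{lem}\label{count}
For every $\epsilon>0$ we have
$\sum_{\Delta(Z)\leq\Delta}\deg Z\ll\Delta^\epsilon$, with a constant depending
only on $\epsilon$ and the embedded model.
\end{lem}

\begin{pf}
Let $B$ be a very general linear section of $S_\C$ of dimension one. It is
smooth and connected, and $\pi_1(B)\to\pi_1(S_\C)$ is surjective. It meets each
of the countably many NL divisors $Z$ in $\deg Z$ points, and these sets of
points are disjoint. So it suffices to bound the number of points of $B$ at
which there is a nonzero integral Hodge class $\lambda\in T$ with
$|\lambda^2|\leq\Delta$.

Cover $B$ by finitely many closed discs and small closed punctured discs. The
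local monodromies are unipotent, being quasi-unipotent and trivial modulo $3$.
Parametrize a punctured disc by $t=e^{2\pi i\tau}$, where $\tau=x+iy$ with
$0\leq x\leq1$ and $y\geq y_0$. By \cite{Sch}, the Hodge filtration there is
$$
F(\tau)=e^{\tau N}\widetilde F(t),
$$
where $\widetilde F$ is holomorphic at $0$, and $\widetilde F(0)$ defines a
mixed Hodge structure with the monodromy filtration $W_\bullet$ of $N$. We also
write $\tau$ for a coordinate on an unpunctured disc. On each piece the local
system is trivialized, and $F(\tau)$ is definable in $\R_{\mathrm{an,exp}}$.
Fix a norm $|\cdot|$ on $T_\C$.

\begin{claim}\label{height}
On each piece, an integral Hodge class with $|\lambda^2|\leq\Delta$ satisfies
$|\lambda|\ll\Delta^{3/2}$.
\end{claim}

The Hodge norm of $\lambda$ is $\|\lambda\|^2=|\lambda^2|$, so the claim is
clear on a disc. On a punctured disc, choose a rational splitting of
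$W_\bullet$ and write $\lambda=\sum_{|j|\leq2}\lambda_j$. The norm estimates
(\cite{Sch}, 6.6, and \cite{CDK}, \S3) say that $\|\lambda\|^2$ is comparable
to $\sum y^j|\lambda_j|^2$. If $\lambda\notin W_0$, some $|\lambda_j|$ with
$j>0$ is bounded below, by integrality. Then $y\ll\Delta$ and
$|\lambda|\ll y\Delta^{1/2}\ll\Delta^{3/2}$.

Suppose that $\lambda\in W_0$. Then
$$
\mu=e^{-\tau N}\lambda=\lambda-\tau N\lambda
$$
lies in $\widetilde F^0(t)\cap W_0$ and is real modulo $W_{-2}$. For small $t$,
all such vectors satisfy $|\mu|\ll|\mu_0|$. Otherwise a limit would give a
nonzero vector in $\widetilde F^0(0)\cap W_{-1}$ which is real modulo $W_{-2}$.
This is impossible: a real vector in $F^0$ of a Hodge structure of weight $-1$
is zero, and $W_{-2}$ has type $(-1,-1)$. As $\mu_0=\lambda_0$ and
$\lambda=e^{xN}{\mathrm{Re}}(\mu)$, we get $|\lambda|\ll\Delta^{1/2}$. The
claim is proved.

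\medbreak
For a given piece, consider the definable set
$$
\Theta=\{(\lambda,\tau)\ :\ 0\neq\lambda\in T_\R,\ \lambda\perp F^1(\tau)\}.
$$
We apply the form of the Pila--Wilkie theorem due to Habegger and Pila
(\cite{HP}, Corollary 7.2). It says that the points of $\Theta$ with $\lambda$
rational of height at most $Q$ have $O(Q^\epsilon)$ distinct coordinates
$\tau$, unless $\Theta$ contains a continuous path $(\lambda(u),\tau(u))$ with
$\lambda(u)$ semialgebraic and $\tau(u)$ not constant. By Claim \ref{height}
it remains to exclude such a path.

Let $\check D$ be the irreducible variety of isotropic $p_g$-planes in $T_\C$.
The planes orthogonal to a given non-isotropic vector form a subvariety of
codimension $p_g$. The vectors $\lambda(u)$ are non-isotropic, and they lie on
an algebraic subset of $\P(T_\C)$ of dimension at most one. Hence all the
$F^1(\tau(u))$ lie in a closed subvariety of $\check D$ of codimension at least
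$p_g-1\geq1$. Since $\tau(u)$ takes uncountably many values, this subvariety
contains the image of the whole universal cover of $B$. But the Zariski closure
of that image is stable under monodromy, hence under $\SO(T_\C)$, which is
transitive on $\check D$. This is a contradiction.
\end{pf}

\medbreak\noindent{\bf 5.3:}
A class on a special fiber may lift only after multiplication by a large power
of $p$. The next lemma controls this power. It is a version of an argument of
Berthelot and Ogus (\cite{BO}, 3.8).

\begin{lem}\label{lift}
Let $p$ be odd, and let $\O$ be a finite extension of $W(\overline\F_p)$ which
is a discrete valuation ring of ramification index $e$. Let $\cY$ be smooth and
projective over $\O$ with $H^2(\cY,\O_\cY)$ torsion free. Let ${\cal L}$ be a
line bundle on the special fiber, some positive power of which extends to
$\cY\otimes\O'$ for a finite extension $\O'$ of $\O$. Then
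${\cal L}^{p^a}$ extends to $\cY$ for some $a$ with $p^a<pe$.
\end{lem}

\begin{pf}
Let $a$ be minimal with $p^a\geq e$. The $a$-th power of the absolute Frobenius
of $\cY_1=\cY\otimes\O/p$ factors through the special fiber. So
${\cal L}^{p^a}$ extends to a line bundle ${\cal L}_1$ on $\cY_1$. The map
$b\mapsto\exp(pb)$ on the formal completion of $\cY$, together with
Grothendieck's existence theorem, gives an exact sequence
$$
\Pic(\cY)\lra\Pic(\cY_1)\overset{o}{\lra}H^2(\cY,\O_\cY),
$$
compatible with base change to $\O'$.

By Frobenius again, two line bundles on $\cY_1\otimes\O'$ which agree on the
special fiber have a common $p$-th power iterate. Hence some positive power of
${\cal L}_1$ extends to $\cY\otimes\O'$. Thus $o({\cal L}_1)$ is torsion, and
so it is zero.
\end{pf}

Assume from now on that $\dim T$ is odd. Every element of $\SO(T)$ has the
eigenvalue $1$. Call a closed point $s$ {\it simple} if this eigenvalue has
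multiplicity one for its Frobenius on $T\otimes\Q_3$. The condition does not
change on passing to a power of Frobenius. It fails only on a proper Zariski
closed subset of $\SO(T)$, and $\Pi^g$ is open in $\SO(T)(\Q_3)$. By Lemma
\ref{cheb}, the points which are not simple form a negligible set.

Fix $p$. In the rest of the proof the constants may depend on $p$, but not on
$q=p^n$.

\begin{claim}\label{disc}
If a simple point $s\in S(\F_q)$ lies in the closure of an NL divisor $Z$, then
$\Delta(Z)\ll q^{2p_g}$.
\end{claim}

\begin{pf}
Let $Y=\cX_s$, a surface over $\F_q$. Frobenius acts on
$\NS(\cX_{\bar s})_\Q$ with finite order, hence trivially. This space has
dimension at least $\rho+1$, by specialization from $Z$. On the other hand,
$q$ is a root of multiplicity $\rho+1$ of the characteristic polynomial of
Frobenius on $H^2$. So $\NS(Y)$ has rank $\rho+1$, and the Tate conjecture
holds for $Y$.

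The Artin--Tate formula is therefore valid (\cite{T}, \cite{Mi}). It reads
$$
\#{\mathrm{Br}}(Y)\cdot|{\mathrm{disc}}\,\NS(Y)|
=q^{\,p_g}\,(\#\NS(Y)_{\mathrm{tor}})^2\prod_{a_i\neq q}(1-a_i/q),
$$
where the $a_i$ are the roots of that polynomial. The exponent
$\chi(\O_Y)-1+\dim\Pic^0(Y)$ in the formula equals $p_g$, since $\chi(\O)$ and
$b_1$ are constant in the family. We have $|a_i|=q$, and the torsion of the
N\'eron--Severi group is bounded in a family (\cite{SGA6}, XIII, 5.1). Hence
$|{\mathrm{disc}}\,\NS(Y)|\ll q^{p_g}$. Taking the orthogonal complement of
the fixed lattice $\NS(X)$, we find a line bundle ${\cal L}$ on $Y$ which is
orthogonal to $\NS(X)$ and satisfies
$$
0<|{\cal L}^2|\ll q^{p_g}.
$$

Put $W=W(\overline\F_q)$. The point $s$ determines a map $\O_{k_0}\to W$. Let
${\cal Z}$ be the base change to $W$ of the closure of $Z$ in $S$. It is flat
over $W$ of relative dimension $\delta-1$. Cut it by $\delta-1$ hyperplanes
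over $W$ which pass through $\bar s$ and meet the special fiber in a set
finite near $\bar s$. The intersection has a component through $\bar s$ which
is finite and flat over $W$. Its degree is at most $\deg Z$, by B\'ezout's
theorem. Its normalization is a point $\Spec(\O)\to{\cal Z}$ reducing to
$\bar s$, with ramification index $e\leq\deg Z$.

Let $\bar x$ be the geometric generic point of $\Spec(\O)$. We have
specialization maps
$$
\NS(\cX_{\bar z})\lra\NS(\cX_{\bar x})\lra\NS(\cX_{\bar s}),
$$
and all three groups have rank $\rho+1$. The first map is a specialization in
characteristic zero, so it has torsion free cokernel (\cite{MP}, Proposition
3.6) and is surjective. The second has finite cokernel, and numerically trivial
line bundles over $\overline\F_q$ are torsion. Thus ${\cal L}$ satisfies the
hypothesis of Lemma \ref{lift}. We conclude that the class of
${\cal L}^{p^a}$ comes from $\NS(\cX_{\bar z})$, with $p^a<pe$. Therefore
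$$
\Delta(Z)\leq p^2e^2|{\cal L}^2|\ll(\deg Z)^2q^{p_g}.
$$
Lemma \ref{count} gives $\deg Z\ll\Delta(Z)^{1/4}$, and the claim follows.
\end{pf}

The closure of an NL divisor $Z$ has at most
$[k_0:\Q]\cdot\deg Z\cdot q^{\delta-1}$ points over $\F_q$. By Claim \ref{disc}
and Lemma \ref{count}, the number of simple points of $S(\F_q)$ lying in the
closure of some NL divisor is $O(q^{\delta-1+\epsilon})$ for every
$\epsilon>0$. Hence the set $\cE$ of closed points which are not simple, or
which lie in the closure of an NL divisor, is negligible.

Take a realization at $s\notin\cE$. By Claim \ref{noNL}, formula
\eqref{formula} holds and the image of $\partial$ has rank $\rho$. Since $s$ is
simple, and the characteristic polynomial of Frobenius is independent of
$\ell$, we have $\tau(Y)=\rho+1$ for every $\ell\neq p$. By \eqref{coker} the
cokernel of $\reg$ has dimension one. Finally $r$ is either $\rho$ or $\rho+1$,
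and the equality $r=\rho+1$ is the Tate conjecture for $Y$. This completes the
proof of Theorem \ref{main2}.

\begin{thebibliography}{SGA6}
\bibitem[An]{An} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and
the theorem of the fixed part, Compositio Math. 82 (1992).
\bibitem[A]{A} M. Asakura, Quintic surface over $p$-adic local fields with
infinite $p$-primary torsion in the Chow group of 0-cycles, arXiv:1005.3362.
\bibitem[AS]{AS} M. Asakura and S. Saito, Surfaces over a $p$-adic field with
infinite torsion in the Chow group of 0-cycles, Algebra Number Theory 1 (2007).
Numbering as in the preprint arXiv:math/0611161.
\bibitem[BKU]{BKU} G. Baldi, B. Klingler and E. Ullmo, On the distribution of
the Hodge locus, Invent. Math. 235 (2024).
\bibitem[BO]{BO} P. Berthelot and A. Ogus, $F$-isocrystals and de Rham
cohomology I, Invent. Math. 72 (1983).
\bibitem[BMP]{BMP} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker,
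J. Waldron and J. Witaszek, Globally $+$-regular varieties and the minimal model
program for threefolds in mixed characteristic, Publ. Math. IH\'ES 138 (2023).
\bibitem[CDK]{CDK} E. Cattani, P. Deligne and A. Kaplan, On the locus of Hodge
classes, J. Amer. Math. Soc. 8 (1995).
\bibitem[CL]{CL} X. Chen and J. Lewis, Noether--Lefschetz for $K_1$ of a
certain class of surfaces, Bol. Soc. Mat. Mexicana 10 (2004).
\bibitem[CTR]{CTR} J.-L. Colliot-Th\'el\`ene and W. Raskind, Groupe de Chow de
codimension deux des vari\'et\'es d\'efinies sur un corps de nombres: un
th\'eor\`eme de finitude pour la torsion, Invent. Math. 105 (1991).
\bibitem[dJ]{dJ} A. J. de Jong, Smoothness, semi-stability and alterations,
Publ. Math. IH\'ES 83 (1996).
\bibitem[D1]{D1} P. Deligne, Hodge cycles on abelian varieties, Lecture Notes
in Math. 900, 1982.
\bibitem[D2]{D2} P. Deligne, Le th\'eor\`eme de Noether, SGA 7 II, Expos\'e
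XIX.
\bibitem[Gr]{Gr} M. Green, A new proof of the explicit Noether--Lefschetz
theorem, J. Differential Geom. 27 (1988).
\bibitem[GGP]{GGP} M. Green, P. Griffiths and K. Paranjape, Cycles over fields
of transcendence degree 1, Michigan Math. J. 52 (2004).
\bibitem[HP]{HP} P. Habegger and J. Pila, O-minimality and certain atypical
intersections, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem[KS]{KS} N. Katz and P. Sarnak, Random matrices, Frobenius eigenvalues,
and monodromy, Amer. Math. Soc., 1999.
\bibitem[Ko]{Ko} B. Kostant, The principal three-dimensional subgroup and the
Betti numbers of a complex simple Lie group, Amer. J. Math. 81 (1959).
\bibitem[LS]{LS} A. Langer and S. Saito, Torsion zero-cycles on the
self-product of a modular elliptic curve, Invent. Math. 125 (1996).
\bibitem[MP]{MP} D. Maulik and B. Poonen, N\'eron--Severi groups under
specialization, Duke Math. J. 161 (2012).
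\bibitem[Mi]{Mi} J. Milne, On a conjecture of Artin and Tate, Ann. of Math. 102
(1975).
\bibitem[MS]{MS} S. M\"uller-Stach, Constructing indecomposable motivic
cohomology classes on algebraic surfaces, J. Algebraic Geom. 6 (1997).
\bibitem[N]{N} M. Nori, On subgroups of $GL_n(\F_p)$, Invent. Math. 88 (1987).
\bibitem[PR]{PR} G. Prasad and A. Rapinchuk, Existence of irreducible
$\R$-regular elements in Zariski-dense subgroups, Math. Res. Lett. 10 (2003).
\bibitem[RS]{RS} A. Rosenschon and V. Srinivas, Algebraic cycles on products of
elliptic curves over $p$-adic fields, Math. Ann. 339 (2007).
\bibitem[SS]{SS} S. Saito and K. Sato, A finiteness theorem for zero-cycles
over $p$-adic fields, Ann. of Math. 172 (2010).
\bibitem[Sch]{Sch} W. Schmid, Variation of Hodge structure: the singularities
of the period mapping, Invent. Math. 22 (1973).
\bibitem[Se]{Se} J.-P. Serre, Lettres \`a Ken Ribet du 1/1/1981 et du
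29/1/1981, \OE uvres IV, no. 133.
\bibitem[SGA1]{SGA1} A. Grothendieck, Rev\^etements \'etales et groupe
fondamental, Lecture Notes in Math. 224, 1971.
\bibitem[SGA6]{SGA6} P. Berthelot, A. Grothendieck and L. Illusie, Th\'eorie
des intersections et th\'eor\`eme de Riemann--Roch, Lecture Notes in Math. 225,
1971.
\bibitem[Sp]{Sp} M. Spie\ss, On indecomposable elements of $K_1$ of a product
of elliptic curves, $K$-Theory 17 (1999).
\bibitem[T]{T} J. Tate, On the conjectures of Birch and Swinnerton-Dyer and a
geometric analog, S\'eminaire Bourbaki 306, 1966.
\bibitem[Ts]{Ts} J. Tsimerman, The Andr\'e--Oort conjecture for ${\cal A}_g$,
Ann. of Math. 187 (2018).
\end{thebibliography}

\end{document}
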